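# Bounded-Arity Submodular Flow in Strongly Polynomial Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a strongly polynomial, almost-linear time algorithm for minimum-cost submodular flow when the constraints are a sum of submodular functions of bounded arity. Function values and capacities are arbitrary reals, and costs are polynomially bounded integers. In particular, a sum of $r$ real-valued submodular functions, each depending on $O(1)$ of $n$ elements, can be minimized deterministically with $(n+r)^{1+o(1)}$ arithmetic operations and comparisons. The result also covers polymatroidal network flows with bounded degrees. Its simplest case, maximum flow, improves the published $O(nm)$ bound to $m^{1+o(1)}$ expected time.

The algorithm is an interior point method whose right-hand side doubles in every phase, while constraints with large slack are discarded. Its main ingredient is a recursive procedure that adds a sparse vector to the right-hand side. The time for this is bounded by the support of the vector plus the decrease of a single potential, which has almost-linear range over the whole execution.

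## 1 Introduction

We consider flow problems whose constraints are submodular functions of few variables. An instance has a set $V$ of $n$ vertices and $r$ *terms*. Term $i$ consists of:

- a set $V_i\subseteq V$ of at most $k$ vertices;
- a *ring family* $\mathcal D_i$ on $V_i$, that is, a family containing $\emptyset$ and $V_i$ and closed under union and intersection;
- a submodular function $F_i:\mathcal D_i\to\mathbb R$ with $F_i(\emptyset)=0$, given as a table;
- a cost vector $c_i\in\{-C,\dots,C\}^{V_i}$, where $C\ge1$.

Let $B(F_i)=\{y\in\mathbb R^{V_i}: y(S)\le F_i(S)\ \forall S\in\mathcal D_i,\ y(V_i)=F_i(V_i)\}$ be the base polyhedron. Padding vectors with zeros, the problem is

$$\min\Big\{\sum_i c_i^\top y_i \;:\; y_i\in B(F_i),\ \sum_i y_i=0\Big\}.\tag{P}$$

With $\hat F_i(q)=\max\{q^\top y:y\in B(F_i)\}$, its optimum is the negative of

$$\min_{p\in\mathbb R^V}\ \sum_i\hat F_i(p-c_i).\tag{D}$$

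For example, an arc $(u,v)$ is a term on $\{u,v\}$ with $F(\{v\})=F(\{u,v\})=0$ and $F(\{u\})$ equal to the capacity. If the arc is uncapacitated, we leave $\{u\}$ out of the family. A vertex demand is a term on one vertex.

An algorithm is *strongly polynomial* if its number of arithmetic operations and comparisons is bounded by a polynomial in the dimensions alone, and it runs in polynomial space on rational inputs. We charge unit time per operation.

For flows in $m$-arc networks, the two notions of polynomiality have moved far apart. Polynomially bounded instances can be solved in $m^{1+o(1)}$ time [CKL+22, BCK+23], and a recent preprint gives near-linear time [NL26]. For arbitrary capacities, the best published bound for maximum flow is $O(nm)$ [KRT94, Orl13]; see [KP26] for a recent account. Dadush, Orlin, Sidford and Végh [DOSV25] improved it for networks with few capacitated arcs or small treewidth, and pointed to any polynomial improvement in general as a long-standing open problem. The analogous gap for shortest paths was closed recently [HLLZ26].

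**Sums of submodular functions.** Minimizing $\sum_iF_i(S\cap V_i)$ is the higher-order version of minimum cut, and is widely used in vision and learning [SK10, Kol12]. It goes beyond cuts: some submodular functions of four variables cannot be expressed by cut functions, even with auxiliary variables [ZCJ09]. Axiotis, Karczmarz, Mukherjee, Sankowski and Vladu [AKMSV21] reduced the integer-valued problem to maximum flow computations, whose number grows with the logarithm of the function values. The published strongly polynomial bounds we know of are at least quadratic. For instance, the augmenting path algorithm analyzed in [ENV17] takes $O(n^2r)$ time for constant $k$.

**Submodular and polymatroidal flows.** Problem (P) is the submodular flow problem of Edmonds and Giles [EG77] for a function that is a sum of small terms. It includes the polymatroidal networks of Lawler and Martel [LM82] and Hassin [Has82] when degrees are bounded. Strongly polynomial algorithms exist for general submodular flow [FT87, FIM02], but their running times are polynomials of high degree.

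### 1.1 Our results

**Theorem 1.1 (Bounded-arity submodular flow).** *Let $k=o(\log(n+r))$ and $C\le(n+r)^{O(1)}$, and suppose that (P) has an optimal solution.*

1. *A deterministic strongly polynomial algorithm finds the optimal value and an integral optimal solution of (D) in $(n+r)^{1+o(1)}$ time.*
2. *A Las Vegas strongly polynomial algorithm finds an optimal solution of (P) in $(n+r)^{1+o(1)}$ expected time.*

Nothing is assumed about the magnitudes of the values $F_i(S)$.

**Corollary 1.2 (Sums of submodular functions).** *A sum of $r$ real-valued submodular functions of arity $o(\log(n+r))$ on $n$ elements can be minimized deterministically in strongly polynomial time $(n+r)^{1+o(1)}$.*

**Corollary 1.3 (Network flows).** *Consider an $m$-arc network with real capacities, or an $m$-arc polymatroidal network with real rank functions and degrees $o(\log m)$. The maximum flow problem, and the minimum-cost flow problem with polynomially bounded integer costs, can be solved in strongly polynomial expected time $m^{1+o(1)}$. The optimal value and an optimal dual solution are found deterministically.*

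Together with the classification of Cohen, Cooper, Jeavons and Krokhin [CCJK06], we also obtain a dichotomy of running times.

**Corollary 1.4 (Boolean valued CSPs).** *Fix a finite set of rational-valued functions of Boolean variables. Minimizing a sum of these functions with nonnegative real weights is either NP-hard, or solvable deterministically in strongly polynomial almost-linear time.*

Theorem 1.1 does not cover arbitrary real costs together with arbitrary real capacities. Whether that problem has a strongly polynomial almost-linear time algorithm remains open, even in graphs.

### 1.2 Submodular flow via injection

We describe a solution of (P) by its vector of slacks $F_i(S)-y_i(S)$. Let $x^*$ be an optimal slack vector, and let $\mathcal W$ be the space of slack changes that preserve the equations. The algorithm maintains an approximate minimizer $x$ of a cost plus a barrier over the affine space $\mathbf 1+\tau x^*+\mathcal W$, and it repeatedly doubles $\tau$. A coordinate that becomes polynomially large must be positive in $x^*$, so we discard its constraint.

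Although $x^*$ is unknown, we can maintain a vector $d$ in the same coset of $\mathcal W$. At any scale, most entries of $\tau d$ are negligible. An entry that is not negligible forces a nearby change within $O(\log(n+r))$ doublings. Each doubling therefore amounts to *injecting* a sparse vector into the right-hand side, and these vectors have almost-linear total support.

The number of doublings may be linear, so an injection cannot afford to inspect the whole instance. Our central technical result is the following; Lemma 5.5 and Section 5.4 give the formal version.

**Theorem 1.5 (Injection, informal).** *Up to subpolynomial factors, an injection takes time proportional to the size of its support plus the decrease of the cost-plus-barrier potential during the injection.*

The potential starts at $O(n+r)$, up to a subpolynomial factor, and is bounded below by the negative of an almost-linear quantity. This gives the running time.

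### 1.3 Overview of the algorithm

**Why injection lowers the potential.** Moving in the direction $x^*$ costs nothing, by complementary slackness, and only increases slacks. At an approximate minimizer, the gradient is almost orthogonal to $\mathcal W$. Hence every *short* vector in the coset $x^*+\mathcal W$ is almost as good a direction as $x^*$, to first order. We find one by solving an undirected transshipment problem among the few vertices in the support.

**Bottlenecks.** A short direction may change a few coordinates by much more than their current values. Scaling it down until this stops could give constant progress in return for processing the whole support. Instead, we apply the direction everywhere except on the overloaded terms. The withheld part has smaller support, and we inject it recursively, recentering after every move. The analysis must show that the pieces applied at different times still act like a single direction.

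**From submodular constraints to graphs.** The barrier assigns a price to every set $S\in\mathcal D_i$. By submodularity, the expensive sets are approximately closed under union and intersection. As a result, the local norm on $\mathcal W$ is within a factor $2^{O(k)}$ of a transportation norm in a graph, and dynamic graph data structures apply.

**Comparison to earlier algorithms.** Discarding constraints with large slack goes back to Tardos [Tar85] and Orlin [Orl93]. The algorithms of [Orl13, DOSV25] maintain reachability along such abundant arcs explicitly, which is their bottleneck. We never compute reachability.

Our centering steps are those of the $\ell_1$ interior point method of [CKL+22, BLS23, CKL+24]. The last of these papers also contracts arcs that acquire large flow, in order to maintain strongly connected components. Approximating a small submodular function by a graph is the idea behind [AKMSV21]; here the approximation is used only for the local norm, while gradients come from the true constraints. Analyses of interior point methods that do not depend on the right-hand side appear in [VY96, ADLNV22], with polynomially many full iterations. Our use of random costs in Section 7 follows the isolation lemma of Gamarnik, Shah and Wei [GSW12].

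### 1.4 Overview of the paper

Section 2 contains preliminaries. Section 3 specifies the data structure used by the meta-algorithm, which is stated in Section 4 and analyzed in Section 5. Section 6 implements the data structure. Section 7 proves Theorem 1.1 and its corollaries.

## 2 Preliminaries

We assume $k\ge2$ and set $N=2^k(r+2n+1)=(n+r)^{1+o(1)}$. Thus $2^{O(k)}=N^{o(1)}$. We assume that $N$ exceeds a suitable constant.

**Ring families.** An *atom* of a ring family is a maximal set of elements that no member separates. We use the following standard facts [Fuj05, Chapter 3].

- **(R1)** The differences of consecutive sets in a maximal chain are the atoms. Hence, if $\delta(V_i)=0$ and $A$ is a union of atoms, then $|\delta(A)|\le2\sum_T|\delta(T)|$, summed over the chain.
- **(R2)** Suppose that for all $u\in T$ and $v\notin T$, a member $S_{uv}$ contains $u$ but not $v$. Then $T=\bigcup_u\bigcap_vS_{uv}$ is a member. Moreover, $x(T)\le\sum_{u,v}x(S_{uv})$ for every nonnegative submodular function $x$.
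- **(R3)** A vector that agrees with $F_i$ on a maximal chain lies in $B(F_i)$.
- **(R4)** The tight sets of $y_i\in B(F_i)$ form a ring family. The cone of feasible directions at $y_i$ is generated by the vectors $\mathbf 1_u-\mathbf 1_v$ such that no tight set contains $u$ but not $v$.

Given a feasible $y$, form the *exchange graph*, with an arc $(u,v)$ of cost $c_{i,u}-c_{i,v}$ for each pair in (R4). Feasible directions of (P) come from circulations in this graph. So $y$ is optimal if and only if there is no negative cycle. A unit of flow on a simple cycle changes each $y_i(S)$ by at most $k$.

**Lemma 2.1.** *If $y$ is optimal, there is an integral $p$ with $\|p\|_\infty\le2nC$ such that all upper level sets of $p-c_i$ are tight for $y_i$, for every $i$.*

*Proof.* Shortest path distances give such a $p$ with $(p-c_i)_u\le(p-c_i)_v$ on every exchange arc of term $i$. Apply (R2) to the family of tight sets. ∎

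**Root arcs.** We add a vertex $o$ and, for each $v\in V$, uncapacitated arcs $(v,o)$ and $(o,v)$ of cost $2nC+1$. Extending $p$ by $p_o=0$ shows that no optimal solution uses these *root arcs*. From now on the instance includes them.

**Slack space.** The *coordinates* are the pairs $(i,S)$ with $S\in\mathcal D_i\setminus\{\emptyset,V_i\}$. Those with the same $i$ form *block* $i$. There are at most $N$ vertices, blocks and coordinates. The slack vector of $y$ has entries $F_i(S)-y_i(S)$.

A family $\delta=(\delta_i)$ with $\delta_i\in\mathbb R^{V_i}$ and $\delta_i(V_i)=0$ has *slack change* $w_{i,S}=-\delta_i(S)$. Let $\mathcal W$ be the space of slack changes of families with $\sum_i\delta_i=0$. We write $z\equiv z'$ if $z-z'\in\mathcal W$.

A vector is *admissible* if each of its blocks, extended by zero at $\emptyset$ and $V_i$, is submodular on $\mathcal D_i$. Slack vectors and $\mathbf 1$ are admissible. Admissibility is preserved by nonnegative combinations, by adding slack changes, and by setting whole blocks to zero.

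Fix an optimal slack vector $x^*$ of maximal support.

**Lemma 2.2 (Dual certificate).** *There is a power of two $\eta\ge N^{-O(1)}$, computable from $N$ and $C$, and a vector $s$ with entries in $[0,1]$, such that:*

1. *$s^\top w=\eta\sum_ic_i^\top\delta_i$ whenever $\sum_i\delta_i=0$ and $w$ is the slack change of $\delta$;*
2. *$s_e=0$ if $x^*_e>0$, and $s_e\ge\eta/N^2$ otherwise.*

*Proof.* Let $y^*$ have slack vector $x^*$, and let $x_e^*=0$. Replace the objective by $k$ times the cost minus the slack of $e$. This again has integral cost vectors $c_i'$.

An exchange cycle of zero original cost does not change the slack of $e$, by the maximality of the support. Every other simple exchange cycle has original cost at least $1$ and changes this slack by at most $k$. So $y^*$ remains optimal.

Take $p$ from Lemma 2.1 for the new objective. Write each $p-c_i'$ as a constant plus a nonnegative combination of the indicators of its level sets, and call the vector of coefficients $s^e$. It is polynomially bounded and vanishes on the support of $x^*$. Also $(s^e)^\top w=\sum_ic_i'^\top\delta_i=k\sum_ic_i^\top\delta_i-w_e$.

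Average the vectors $(s^e+\mathbf 1_e)/k$ over all $e$ with $x_e^*=0$, and scale by a sufficiently small $\eta$. ∎

The algorithm does not know $s$ or $x^*$.

**Reduced instances.** The algorithm replaces families $\mathcal D_i$ by smaller ring families, thereby *dropping* coordinates. It never drops the coordinate of a root arc. All vectors, and the space $\mathcal W$, are then restricted to the current coordinates. This preserves congruences and admissibility.

The *classes* are the connected components of the hypergraph formed by the atoms of all current families. Each class has a representative vertex. Moving mass within an atom changes no slack. Therefore the slack change of $\delta$ lies in $\mathcal W$ whenever $\sum_i\delta_i$ sums to zero on each class.

We define the *canonical vector* $d$ as follows. For each term other than a root arc, choose $y_i$ by (R3) from a maximal chain of the current family. For each class, cancel the total of $\sum_iy_i$ on it using one root arc at its representative. After moving mass within atoms, this is a feasible solution of the reduced instance. Let $d$ be its slack vector. Then $d\equiv x^*$.

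**Lemma 2.3.** *If $\tau\geq 0$ and $\tau d\equiv z$, then $\tau\|d\|_\infty\le N^2\|z\|_\infty$.*

*Proof.* Write $\tau d_{i,S}=z_{i,S}-\delta_i(S)$ with $\sum_i\delta_i=0$. Except on the root arcs that carry flow, $d_i$ vanishes on a maximal chain. For these terms, $|\delta_i(A)|\le2\|z\|_\infty$ on every atom $A$, so $\tau d_{i,S}\le(2k+1)\|z\|_\infty$.

Each class other than $\{o\}$ meets at most one root arc that carries flow. Summing $\sum_i\delta_i=0$ over the class bounds the entry of $\delta$ on that arc by $2kN\|z\|_\infty$. ∎

**The barrier.** For $t>0$, let
$$\phi(t)=\frac1t-\log t,\qquad \ell(t)=-\phi'(t)=\frac1t+\frac1{t^2}.$$
We call $\ell(x_e)$ the *price* of coordinate $e$, and set $\|z\|_x=\sum_e\ell(x_e)|z_e|$. Dropped coordinates have price zero.

The function $1/\ell(t)=t^2/(1+t)$ is increasing, $1$-Lipschitz and at most $t$. Hence
$$|\ell(t')/\ell(t)-1|\le\ell(t')\,|t-t'|.\tag{1}$$
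Further, if $\ell(t)|t'-t|\le\epsilon\le1/2$, then
$$t'=(1\pm\epsilon)t,\qquad\ell(t')=(1\pm2\epsilon)\ell(t),\qquad\phi(t')-\phi(t)=-\ell(t)(t'-t)\pm2\epsilon\,\ell(t)|t'-t|.\tag{2}$$
Finally, $\ell(at)\ge\ell(t)/a^2$ for $a\ge1$.

## 3 A Data Structure for Centering and Routing

Let $P=N^5/\eta$. The data structure holds a positive admissible vector $x$, called the *state*, with all entries below $2P$. It has parameters $\alpha,\epsilon,\gamma$, and we put $\beta=\alpha/\gamma$. The state is *centered* if
$$|(s-\ell(x))^\top w|\le\alpha\|w\|_x\qquad\text{for all }w\in\mathcal W.$$

For a current coordinate let $\phi_e=\phi(x_e)$, and for a dropped coordinate let $\phi_e=\phi(2P)-1$. The *potential* is $\Phi=s^\top x+\sum_e\phi_e$, summed over all original coordinates.

**Definition 3.1.** The data structure supports three operations.

- **Center** performs steps and drops until $x$ is centered.
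  - A *step* adds some $w\in\mathcal W$ to $x$. It has a *weight* $\omega\in[\epsilon/2,\epsilon]$ with $\|w\|_x\le\omega$, and lowers $\Phi$ by at least $\beta\omega$.
  - A *drop* shrinks one family $\mathcal D_i$, removing only coordinates with $x_e\ge P/k^2$. Its weight is the number of removed coordinates. It lowers $\Phi$ by at least its weight.
- **Route**$(a)$ takes an admissible vector $a$, listed on $K$ blocks. It returns a number $\Lambda\le\gamma\min_{z'\equiv a}\|z'\|_x$.
- **Push**$(h)$, called directly after Route$(a)$, chooses $z\equiv a$ with $\|z\|_x\le\Lambda$. Let $J=\{i:\|hz_i\|_x>\epsilon\}$. It adds $hz$ to $x$ on the blocks outside $J$, and returns the restriction of $hz$ to $J$ explicitly. The *weight* of the push is $h\Lambda$.

Every Push will be followed by Center.

**Theorem 3.2.** *There is $\gamma=N^{o(1)}$, with $\gamma\ge2$ and independent of $\alpha$ and $\epsilon$, such that the following holds whenever $\alpha\le1/10$ and $N^{-o(1)}\le\epsilon\le\beta/5$. Suppose that $x\ge N^{-2}$ throughout, that $s$ vanishes on all dropped coordinates, and that all arguments are fixed-point numbers with $O(\log^2N)$ bits.*

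*Then the operations can be implemented deterministically with $N^{1+o(1)}$ initialization time. Each operation takes amortized time $N^{o(1)}(1+K+\text{weight}/\epsilon)$, where $K=0$ for Center. If the entries of $a$ are multiples of a power of two, then so are those of $z$, with the same power.*

We prove this in Section 6.

## 4 The Meta-Algorithm

For a large absolute constant $c_1$ and a small absolute constant $c_2$, set
$$D=\Big\lceil\sqrt{\log N/\log\gamma}\Big\rceil,\qquad\rho=N^{1/D},\qquad\alpha=\frac1{16(c_1\gamma^2)^D},\qquad\epsilon=\frac{c_2\beta}D.$$
Then $\rho$, $1/\alpha$ and $1/\epsilon$ are all $N^{o(1)}$. Let $\theta$ be the largest power of two not exceeding $N^{-9}$.

**Algorithm 1: Solve**

1. Set $x\leftarrow\mathbf 1$ and $\tau\leftarrow0$. Call Center, and compute $d$.
2. While $d\ne0$, perform the following *phase*:
   1. Set $\tau\leftarrow\max\{\tau,\theta/\|d\|_\infty\}$. Call block $i$ *active* if $\tau\|d_i\|_\infty\ge\theta$.
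   2. On the active blocks set $a_{i,S}=\theta\big(\lfloor\tau d_{i,S}/\theta\rfloor+|S|\,|V_i\setminus S|\big)$. Elsewhere $a=0$.
   3. Call Inject$(a)$, and set $\tau\leftarrow2\tau$.
   4. Update the entries of $d$ affected by drops.
3. Return the reduced instance.

**Algorithm 2: Inject$(a)$**

1. Let $K$ be the number of blocks listed in $a$, and set $t\leftarrow0$.
2. While $t<1$, perform the following *iteration*:
   1. Set $\Lambda\leftarrow$ Route$(a)$.
   2. Let $h$ be the largest power of two with $h\le1-t$ and $h\Lambda\le\epsilon K/\rho$ that also satisfies the following. In the first iteration, $h\Lambda\le\epsilon$. In later iterations, $h$ is at most twice its previous value.
   3. Set $a'\leftarrow$ Push$(h)$, and call Center.
   4. If $J\ne\emptyset$, call Inject$(a')$.
   5. Set $t\leftarrow t+h$.

The vector $a$ in Algorithm 1 is admissible. Indeed, rounding violates a submodular inequality by less than $2\theta$, while $|S|\,|V_i\setminus S|$ satisfies it with margin at least $2$ for incomparable sets. Hence all later states and arguments are admissible.

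By induction, Inject$(a)$ changes $x$ by a vector congruent to $a$. A recursive call has $|J|<h\Lambda/\epsilon\le K/\rho$ blocks, so the recursion has at most $D$ levels.

## 5 Analyzing the Framework

**Theorem 5.1.** *Algorithm 1 is strongly polynomial and runs in $N^{1+o(1)}$ time. It ends with $d=0$, and every coordinate that it drops is positive in $x^*$.*

### 5.1 Maintaining the invariants

We prove the next two lemmas together by induction on time. We may therefore assume Theorem 3.2 for all earlier operations.

**Lemma 5.2.** *Before and after each top-level call to Inject and the accompanying doubling of $\tau$, we have $x\equiv\mathbf 1+\tau x^*+\xi$ with $\|\xi\|_1\le1/2$. In each phase, $\|a-\tau d\|_1\le N^{-7}$. The total number of active blocks over all phases is $O(kN\log N)$.*

*Proof.* Raising $\tau$ at the start of a phase adds at most $N\theta$ to $\|\xi\|_1$, since $d\equiv x^*$. The rounding error is at most $k^2N\theta$. Together they are at most $N^{-7}$.

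As $x<2P$, Lemma 2.3 gives $\tau\|d\|_\infty\le N^{O(1)}$ in every phase. Since $\tau$ at least doubles, a block can be active in only $O(\log N)$ phases without its part of $d$ changing. A drop changes one term and $O(k)$ classes, and there are at most $N$ drops. This bounds the number of active blocks.

Every phase has an active block. So there are at most $N^2$ phases, which gives the bound on $\xi$. ∎

Define the convex function $\Theta(x)=\sum_e(1+s_ex_e+1/x_e)$, summed over the current coordinates.

**Lemma 5.3.** *At all times $\Theta(x)\le N^2$. Consequently, the hypotheses of Theorem 3.2 hold, and only coordinates with $x_e^*>0$ are dropped.*

*Proof.* First let $x$ be centered, and let $\hat x\equiv x$ be positive. Centering gives
$$s^\top x+(1-\alpha)\,\ell(x)^\top\hat x\le s^\top\hat x+(1+\alpha)\sum_e(1+1/x_e).$$
We have $\ell(x_e)\ge x_e^{-2}$ and $(2+\alpha)/x_e-(1-\alpha)\hat x_e/x_e^2\le3/\hat x_e$. It follows that
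$$\Theta(x)\le3\,\Theta(\hat x).\tag{3}$$

Consider a call Inject$(a)$ that starts at $x^0$. Call a positive $T\equiv x^0+a$ a *target*. Suppose that $\Theta(x^0)$ and $\Theta(T)$ are at most $B$.

- At the start of an iteration, $x\equiv(1-t)x^0+tT$. Hence $\Theta(x)\le3B$ by (3).
- After the push, $\Theta\le4B$ by (2). After centering, $\Theta\le12B$ by (3).
- With $x$ the state at the start of the iteration, $x+\frac h{1-t}(T-x)$ is a target for the recursive call. Its value of $\Theta$ is at most $3B$.

At the top level we can take $B=15N$, by Lemma 5.2, (3) and $s^\top x^*=0$. So $\Theta\le12^D\cdot15N$ before and after every call to Center.

During Center, $\Phi$ only decreases. Always $\Phi\le2\Theta$ and $\Theta\le\Phi+O(N\log P)$. Thus $\Theta\le N^{1+o(1)}\le N^2$ throughout.

In particular, $x\ge N^{-2}$. A coordinate with $x_e\ge P/k^2$ has $s_e<\eta/N^2$, so $s_e=0$ and $x^*_e>0$ by Lemma 2.2.

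Finally, the top-level arguments are polynomially bounded. A recursive argument has $\|a'\|_x\le N$, so its entries are at most $2PN$. Hence $\Lambda\le N^{O(1)}$ and $h\ge N^{-O(1)}$. Each level adds $O(\log N)$ fractional bits, so $O(\log^2N)$ bits suffice. ∎

### 5.2 Stability of the pieces

For Sections 5.2 and 5.3, fix one top-level call Inject$(a)$. Put $a^*=\tau x^*+(a-\tau d)$, so that $a^*\equiv a$. Prices are at most $2N^4$, and $s^\top x^*=0$. So Lemma 5.2 gives, for every state $x$,
$$(s-\ell(x))^\top a^*\le1-\|a^*\|_x.\tag{4}$$

**Notation.** The iterations of all nested calls form a forest with levels $0,\dots,D-1$. We write $\mu\prec\nu$ if $\mu$ is a proper ancestor of $\nu$. For an iteration $\nu$ we use the following.

- Its *duration* $h_\nu$ is the product of the values $h$ of $\nu$ and its ancestors. If $\nu$ has children, their durations sum to $h_\nu$.
- The centered states at its start and its end are $x_\nu$ and $x'_\nu$. The end comes after the recursive call.
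- The weight of its push is $\Lambda_\nu$.
- The push adds a *piece* to $x$, which we write as $h_\nu v_\nu$. The piece has norm at most $\Lambda_\nu$ at $x_\nu$, and each coordinate contributes at most $\epsilon$ to this norm.
- $G_\nu=\|a^*\|_{x'_\nu}$ and $R_\nu=\sum_{\mu\prec\nu}\|v_\mu\|_{x'_\nu}$.

By induction, the argument of the call containing $\nu$, divided by the total duration of that call, is congruent to $a^*-\sum_{\mu\prec\nu}v_\mu$. In particular, for a leaf $\nu$,
$$V_\nu:=\sum_{\mu\preceq\nu}v_\mu\equiv a^*.$$

A piece is applied all at once, but we charge its cost gradually. Let $Q$ start at $s^\top x$. It increases by $s^\top w$ at each step $w$, and by $h_\nu s^\top V_\nu$ at the push of each leaf $\nu$. Set $\Psi=Q+\sum_e\phi_e$. Then $\Psi=\Phi$ at the start and at the end of the top-level call.

Let $X_\nu$ be the net decrease of $\Psi$ during $\nu$. Let $Z_\nu$ be the sum of three quantities: the duration $h_\nu$, the weights of all steps, drops and pushes during $\nu$, and all individual decreases of $\Psi$ during $\nu$. Define $X$ and $Z$ in the same way for the whole call, which has duration $1$. On each level, the numbers $Z_\nu$ sum to at most $Z$.

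**Lemma 5.4.** *For $\mu\preceq\nu$,*
$$\operatorname{err}(\mu,\nu):=\sum_e\big|\ell(x'_{\nu,e})-\ell(x_{\mu,e})\big|\,|v_{\mu,e}|=O(\epsilon)\,(Z_\mu/h_\mu+R_\nu).\tag{5}$$
*Moreover,*
$$(1-\alpha)\,h_\nu G_\nu\le X_\nu+O(\alpha Z_\nu+h_\nu R_\nu+h_\nu).\tag{6}$$

*Proof.* Consider the period from the start of $\mu$ to the end of $\nu$. Let $t\le h_\mu$ be the total duration of its leaves, and let $\Delta$ denote change over the period. Write $x=x'_\nu$, $\ell=\ell(x)$ and $S=\|x-x_\mu\|_x$.

Let $Y$ be the sum of the steps in the period and the vectors $h_\lambda V_\lambda$ of its leaves $\lambda$. Then $Y\equiv ta^*$ and $s^\top Y=\Delta Q$.

An iteration lying wholly within the period contributes equally to $Y$ and to $x-x_\mu$. Therefore
$$x-x_\mu-Y=\sum_{\lambda\prec\nu}t_\lambda v_\lambda\qquad\text{with }|t_\lambda|\le h_\mu.$$
This vector has norm at most $h_\mu R_\nu$ at $x$. Apply the centering inequality to $Y-ta^*$ and use (4):
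$$(1-\alpha)\,tG_\nu+\ell^\top(x_\mu-x)\le-\Delta Q+\alpha S+2h_\mu R_\nu+h_\mu.\tag{7}$$

By (2), the total variation of the $\phi_e$ over the period, summed over the coordinates still present, is at most $2Z_\mu$. A coordinate dropped during the period has $\Delta\phi_e\le0$. Hence
$$-\Delta Q=-\Delta\Psi+\sum_e\Delta\phi_e\le3Z_\mu.$$
If $x_e>x_{\mu,e}$, then $\ell_e(x_e-x_{\mu,e})\le|\Delta\phi_e|$. Hence $\ell^\top(x_\mu-x)\ge S-4Z_\mu$. Substituting both bounds in (7) gives
$$S=O(Z_\mu+h_\mu R_\nu).$$

By (1), the relative price changes over the period sum to at most $S$ plus the number of coordinates dropped in it. Since $\ell(x_{\mu,e})\,h_\mu|v_{\mu,e}|\le\epsilon$, we obtain (5).

For (6), take $\mu=\nu$, so that $t=h_\nu$. Convexity of $\phi$ gives $\ell^\top(x_\nu-x)\ge\sum_e\Delta\phi_e$. Substitute this and the bound on $S$ in (7). ∎

### 5.3 Bounding the total weight

Let $W$ be the total weight of steps and drops, and let $M=\sum_\nu\Lambda_\nu$. Let $M_j$ and $M_{<j}$ be the parts of this sum on level $j$ and on the levels below $j$.

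**Lemma 5.5 (Injection).** *We have $X\ge-3$ and $W+M=O\big((X+4)/\beta\big)$.*

*Proof.* All implicit constants are absolute. Write $X^+=\max\{X,0\}$.

*Step 1: the total error.* We have $\|v_\mu\|_{x'_\nu}\le\Lambda_\mu/h_\mu+\operatorname{err}(\mu,\nu)$. Sum this over $\mu\prec\nu$. Since $\epsilon D$ is small, (5) gives
$$R_\nu\le2\sum_{\mu\prec\nu}\frac{\Lambda_\mu+O(\epsilon)Z_\mu}{h_\mu}.$$
Disjoint iterations below $\mu$ have total duration at most $h_\mu$. Therefore
$$\sum_{\nu\text{ on level }j}h_\nu R_\nu\le2M_{<j}+O(\epsilon DZ),\qquad\sum_{\nu\text{ leaf}}h_\nu R_\nu\le2M+O(\epsilon DZ)=O(Z).\tag{8}$$
Applying (5) once more,
$$\mathrm{Err}:=\sum_{\nu\text{ leaf}}h_\nu\sum_{\mu\preceq\nu}\operatorname{err}(\mu,\nu)=O(\epsilon DZ).$$
The sum of $h_\nu\|V_\nu\|_{x'_\nu}$ over all leaves is at most $M+\mathrm{Err}$. Over the leaves on levels below $j$, it is at most $M_{<j}+\mathrm{Err}$.

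*Step 2: the effect of the pushes.* For a leaf $\nu$, centering at $x'_\nu$ and (4) give
$$(s-\ell(x'_\nu))^\top V_\nu\le\alpha\|V_\nu\|_{x'_\nu}+1.\tag{9}$$
By (2), the push of $\mu$ changes $\sum_e\phi_e$ by at most $-h_\mu\ell(x_\mu)^\top v_\mu+2\epsilon\Lambda_\mu$. Distribute this over the leaves $\nu\succeq\mu$ in proportion to their durations, and add the changes of $Q$. The net change of $\Psi$ due to all pushes is then at most
$$\sum_{\nu\text{ leaf}}h_\nu(s-\ell(x'_\nu))^\top V_\nu+\mathrm{Err}+2\epsilon M\le\alpha M+O(\epsilon DZ)+1.$$
Steps and drops lower $\Psi$ by at least $\beta$ times their weight. Hence
$$\beta W\le X+\alpha M+O(\epsilon DZ)+1.\tag{10}$$

Only pushes can raise $\Psi$. Inequality (9) implies $s^\top V_\nu\le2\|V_\nu\|_{x'_\nu}+1$. So the individual increases caused by pushes on levels below $j$ sum to at most
$$4M_{<j}+O(\epsilon DZ)+1.\tag{11}$$
The sum of all individual decreases of $\Psi$ equals $X$ plus the sum of all individual increases. Taking $j=D$ in (11), we get $Z=O(X^++W+M+1)$. For small enough $c_2$, inequality (10) now yields
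$$\tfrac\beta2W\le X+\tfrac\beta2X^++2\alpha M+2.\tag{12}$$
Since $\alpha/\beta=\gamma$, it also follows that
$$\epsilon DZ\le\alpha Z=O(\gamma)\,(X^++\alpha M+1).\tag{13}$$

*Step 3: the weight of the pushes.* Outside the iterations on level $j$, only pushes on lower levels raise $\Psi$. So the numbers $X_\nu$ on level $j$ sum to at most $X$ plus the quantity (11). Summing (6) and using (8),
$$\sum_{\nu\text{ on level }j}h_\nu(G_\nu+R_\nu)=O(X^++M_{<j}+\alpha Z+1).$$

Suppose that $\nu^+$ follows $\nu$ in the same call. It starts at $x'_\nu$, and $h_{\nu^+}\le2h_\nu$. Comparing with the vector $a^*-\sum_{\mu\prec\nu}v_\mu$, the guarantee of Route gives
$$\Lambda_{\nu^+}\le2\gamma\,h_\nu(G_\nu+R_\nu).$$
The first iteration of a call has weight at most $\epsilon$. For a recursive call, this is less than the weight of the parent's push. Together with (13), we obtain
$$M_j=O(\gamma^2)\,(X^++M_{<j}+\alpha M+1).$$

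Solving over the $D$ levels gives $M\le(c_1\gamma^2)^D(X^++\alpha M+1)$ for large enough $c_1$. By the choice of $\alpha$, this implies $\alpha M\le(X^++1)/8$. Then (12) gives
$$0\le\tfrac\beta2W\le X+X^+/2+3.$$
Both claims follow. ∎

### 5.4 Running time and strong polynomiality

*Proof of Theorem 5.1.* Lemmas 5.2 and 5.3 give termination and the claim about dropped coordinates.

Consider a call to Inject with $K$ blocks. Call an iteration *full* if $h\Lambda>\epsilon K/(2\rho)$. Every other iteration, except the first, either doubles $h$ or at least halves $1-t$. Since $h\ge N^{-O(1)}$, the call has $O(\log^2N)(1+f)$ iterations, where $f$ is the number of full ones.

For a full iteration $\nu$ we have $K\le2\rho\Lambda_\nu/\epsilon$. For a recursive call with parent $\mu$ we have $K\le\Lambda_\mu/\epsilon$. By Theorem 3.2, a top-level call with $K$ blocks therefore takes amortized time $N^{o(1)}(K+W+M)$. By Lemma 5.5, this is $N^{o(1)}(K+X+4)$.

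The values $K$ sum to $N^{1+o(1)}$ by Lemma 5.2. The values $X$ telescope, because $\Phi\le2N$ initially and $\Phi\ge N(\phi(2P)-1)$ always. The same bounds limit the weight of the initial Center.

We maintain the classes and their totals with union-find, and the numbers $\|d_i\|_\infty$ in a heap. The floors in Algorithm 1 are polynomially bounded, so each takes $O(\log N)$ comparisons. The total time is $N^{1+o(1)}$.

Finally, the entries of $d$ are integer combinations of input values with polynomially bounded coefficients. The number $\tau$ is the inverse of such an entry times a power of two with polynomially bounded exponent. The data structure receives only numbers with $O(\log^2N)$ bits. So the algorithm runs in polynomial space on rational inputs. ∎

## 6 Data Structures

This section proves Theorem 3.2. We use three known results. In each, the graph has $m$ edges and its data have polylogarithmic bit length.

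**Theorem 6.1 (Min-ratio cycles [CKL+24, Section 3]).** *Consider an undirected graph with positive edge lengths and antisymmetric edge gradients, under edge insertions and deletions. The ratio of a closed walk is its total gradient divided by its length.*

*For some $\kappa=m^{-o(1)}$, there is a deterministic data structure with initialization time $m^{1+o(1)}$ and amortized update time $m^{o(1)}$. It explicitly maintains a forest of copies of graph edges, with $m^{o(1)}$ copies of each edge. It provides a closed walk whose ratio is at most $\kappa$ times the (nonpositive) minimum ratio of a cycle. The walk is given as $m^{o(1)}$ forest paths and single edges.*

**Theorem 6.2 (Vertex sparsifiers [KMP24, Theorem 1.1]).** *Consider an undirected graph with positive lengths, under insertions and deletions of edges and of terminals. A deterministic data structure with initialization time $m^{1+o(1)}$ and update time $m^{o(1)}$ maintains a graph $H$ of size $(|A|+1)m^{o(1)}$, where $A$ is the terminal set. Distances between terminals in $H$ are at least the true distances, and at most $m^{o(1)}$ times larger.*

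**Theorem 6.3 (Static flows [BCK+23]).** *An integral minimum-cost flow, and single-source shortest paths with possibly negative integral lengths, can be computed deterministically in $m^{1+o(1)}$ time.*

### 6.1 The local norm is graphic

For each block we keep a *recorded value* $\bar x_i$. It is an earlier state of that block, with $\ell(x_e)=(1\pm\epsilon)\ell(\bar x_e)$ on all its coordinates. For $u,v\in V_i$, let $\lambda^0_{uv}$ be the sum of the recorded prices of the sets of $\mathcal D_i$ that separate $u$ and $v$.

The graph $G$ has an edge for every block $i$ and pair $u,v\in V_i$. With $\zeta=1/(2PN^3)$, its length and gradient are
$$\lambda_{uv}=2\lambda^0_{uv}+\zeta,\qquad g_{uv}=\eta(c_{i,u}-c_{i,v})+\sum_S\ell(\bar x_{i,S})\big(\mathbf 1_S(u)-\mathbf 1_S(v)\big).$$
Both are rounded upward to precision $\epsilon\zeta$. The root arcs make $G$ connected.

A unit of flow from $u$ to $v$ on this edge adds $\mathbf 1_u-\mathbf 1_v$ to $\delta_i$. A flow $f$ thus has a slack change $w$, and $\|w\|_x\le\lambda^\top|f|$. If $f$ is a circulation, then $w\in\mathcal W$, and Lemma 2.2 gives
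$$g^\top f=(s-\ell(x))^\top w\pm3\epsilon\,\lambda^\top|f|.\tag{14}$$

For a fixed block, let $\mathcal L_t$ be the ring family generated by the sets of recorded price at least $t$. By (R2), every nontrivial $T\in\mathcal L_t$ has $\bar x_{i,T}\le k^2\ell^{-1}(t)$. Hence
$$\ell(\bar x_{i,T})\ge t/k^4\qquad\text{for all nontrivial }T\in\mathcal L_t.\tag{15}$$

**Lemma 6.4 (Lifting).** *Let $\delta$ have slack change $w$. Let $b$ place the total of $\sum_i\delta_i$ over each class on its representative. Then there is a flow $f$ in $G$ with divergence $b$ and slack change $w$, such that $\lambda^\top|f|\le2^{O(k)}\|w\|_x$.*

*Proof.* Concentrate each $\delta_i$ on one element per atom. Then $\|\delta_i\|_1\le2k\|w\|_\infty$ by (R1). Route $\delta_i$ on a minimum spanning tree of $V_i$ with respect to $\lambda^0$.

Consider a tree edge with $\lambda^0=t>0$, and let $A$ be one side of its fundamental cut. The edge carries $|\delta_i(A)|$. Every pair across the cut has $\lambda^0\ge t$, so it is separated by a set of recorded price at least $t/2^k$. Thus $A$ is a union of atoms of $\mathcal L_{t/2^k}$. By (R1) and (15),
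$$t\,|\delta_i(A)|\le2^{k+1}k^4\|w_i\|_{\bar x}.$$
Summing over tree edges and blocks gives $(\lambda^0)^\top|f|\le2^{O(k)}\|w\|_x$.

Next, move the divergence to the class representatives along a spanning forest of edges inside atoms. These edges have $\lambda^0=0$ and change no slack. The resulting flow has $\|f\|_1\le N^3\|w\|_\infty\le2PN^3\|w\|_x$. So $\zeta\|f\|_1\le\|w\|_x$. ∎

**Lemma 6.5 (Local fitting).** *Let $a$ be listed on $K$ blocks. In time $2^{O(k)}K$ we can find a family $\delta^0$ on these blocks with the following property. Let $z^0_{i,S}=a_{i,S}-\delta^0_i(S)$. Then every $z'\equiv a$ satisfies $\|z'-z^0\|_x\le2^{O(k)}\|z'\|_x$.*

*Proof.* The families $\mathcal L_t$ of a block are nested. By successive refinement, choose a maximal chain of $\mathcal D_i$ that contains a maximal chain of every $\mathcal L_t$. Choose $\delta_i^0$ so that $\delta^0_i(V_i)=0$ and $\delta_i^0(T)=a_{i,T}$ on the chain. This uses only subtractions.

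The vector $w=z'-z^0$ is a slack change. It agrees with $z'$ on the chain and on all unlisted blocks. A set $S$ of recorded price $t$ belongs to $\mathcal L_t$. By (R1) and (15), $t|w_{i,S}|\le2k^4\|z'_i\|_{\bar x}$. Sum over $S$ and $i$. ∎

### 6.2 Maintaining the state

We run the structure of Theorem 6.2 on $G$, and two copies of the structure of Theorem 6.1. The first copy uses the gradients $g$, and the second uses zero gradients.

Each block is stored as its recorded value plus the slack change of the flow pushed over its edges since it was recorded. Flow on forest paths is kept in link-cut trees [ST83], together with the accumulated absolute amount on each forest edge. When a forest edge disappears, both numbers move to explicit counters for the graph edge that it copies.

As in [CKL+22, Lemma 3.3], the trees detect when an accumulated amount times the edge length passes a threshold. A block has $N^{o(1)}$ edge copies. With a threshold of $\epsilon N^{-o(1)}$, we can therefore *report* a block no later than when the total length-weighted flow pushed through it reaches $\epsilon/2$. Each report is paid for by $\epsilon N^{-o(1)}$ of length-weighted flow.

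After each step or push, we *refresh* the reported blocks. This means computing their exact values, recording them, resetting their counters and replacing their edges in $G$. A refresh takes amortized time $N^{o(1)}$. By (2), the recorded prices stay accurate.

### 6.3 Centering

**Drops.** Suppose that a refreshed block has $x_{i,S}\ge P$. By (R2), there are $u\in S$ and $v\notin S$ such that every $T\in\mathcal D_i$ containing $u$ but not $v$ has $x_{i,T}\ge P/k^2$. We drop all these sets and refresh the block. The remaining sets form a ring family.

Center performs all such drops before any further step. Thus all recorded values are below $P$ before each step or push, and $x<2P$ always.

**Steps.** Let $\gamma_0=2^{O(k)}$ be the factor in Lemma 6.4, and put $q=\alpha/(2\gamma_0)$. We will choose $\gamma\ge4\gamma_0/\kappa$, so that $\kappa q\ge2\beta\ge10\epsilon$.

While the first min-ratio structure provides a walk of ratio at most $-\kappa q$, we push flow around that walk. The amount is a power of two, chosen so that the amount times the length is some $\omega\in[\epsilon/2,\epsilon]$. By (2) and (14), this lowers $\Phi$ by at least $(\kappa q-5\epsilon)\omega\ge\beta\omega$.

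When the loop ends, every cycle has ratio greater than $-q$. Lift any $w\in\mathcal W$ to a circulation by Lemma 6.4. Then (14) gives
$$|(s-\ell(x))^\top w|\le(q+3\epsilon)\gamma_0\|w\|_x\le\alpha\|w\|_x.$$
So $x$ is centered.

### 6.4 Routing and pushing

**Route.** Compute $\delta^0$ and $z^0$ by Lemma 6.5. Let $b$ place the class totals of $-\sum_i\delta_i^0$ on the representatives. It has at most $kK$ nonzero entries. Adding to $z^0$ the slack change of any flow with divergence $b$ gives a vector congruent to $a$.

Let $\mathrm{opt}=\min_{z'\equiv a}\|z'\|_x$. By Lemma 6.5, $\|z^0\|_x\le2^{O(k)}\mathrm{opt}$. Applying Lemma 6.4 to $z'-z^0$ for the minimizer $z'$ shows that $b$ can be routed in $G$ with total length at most $2^{O(k)}\mathrm{opt}$.

Make the support of $b$ the terminal set, and solve the transshipment problem in $H$ by Theorem 6.3. Let $L$ be its cost. Using link-cut trees, decompose the flow into $KN^{o(1)}$ paths, and keep only their endpoints and amounts. Return
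$$\Lambda=2\|z^0\|_{\bar x}+2L/\kappa.$$
Then $\Lambda\le\gamma\cdot\mathrm{opt}$ for a suitable $\gamma=N^{o(1)}$ that does not depend on $\alpha$ or $\epsilon$.

**Push.** For each pair of endpoints $u,v$, insert into the second min-ratio structure a temporary edge from $v$ to $u$, of length $\zeta$ and gradient $-1$. The walk it provides contains a $u$–$v$ walk in $G$ of length at most $(2/\kappa)\operatorname{dist}_G(u,v)$. If the temporary edge is used several times, we cut the walk at those places and keep the shortest part joining $u$ and $v$. We push $h$ times the amount of the pair along this walk, and delete the temporary edge.

Together with $hz^0$, these pushes make up $hz$ for some $z\equiv a$ with $\|z\|_x\le\Lambda$. All amounts in $z$ lie on the same grid as the entries of $a$.

A block that is neither listed in $a$ nor reported has $\|hz_i\|_x\le\epsilon$. For each of the other blocks, we read its value before and after the push. The earlier values are obtained by undoing the link-cut operations of this push, reading, and redoing them. This determines $J$ and the restriction of $hz$ to $J$.

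We restore the blocks of $J$ to their earlier values, and then refresh all blocks that were examined. The amortized time is $N^{o(1)}(K+h\Lambda/\epsilon)$. This completes the proof of Theorem 3.2. ∎

## 7 Flow and Minimization Algorithms

*Proof of Theorem 1.1.* Run Algorithm 1. At termination $d=0$. Move the remaining imbalances within each class along a spanning forest of pairs inside atoms. This gives a feasible solution $y$ of the reduced instance that uses no root arc, and for which every remaining constraint is tight.

The vector $s$ vanishes on the dropped coordinates. By Lemma 2.2, any feasible solution of the reduced instance with slack vector $x$ has cost $\mathrm{OPT}+s^\top x/\eta$, where OPT is the optimum of (P). Therefore $y$ is optimal for the reduced instance and has cost OPT.

*The dual solution.* Impose the constraint $(p-c_i)_u\le(p-c_i)_v$ whenever every remaining set of term $i$ that contains $u$ also contains $v$. These are $O(k^2N)$ difference constraints with polynomially bounded integer data. They are feasible by Lemma 2.1, applied to the reduced instance. We find an integral solution $p$ by Theorem 6.3.

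By (R2), the upper level sets of $p-c_i$ are remaining sets, so they are tight for $y_i$. Hence $\hat F_i(p-c_i)\le(p-c_i)^\top y_i$. Summing over $i$ shows that $p$ has value at most $-\mathrm{OPT}$ in (D). The root arcs contribute nonnegative terms, so $p$ is optimal for the original instance.

*The primal solution.* Before adding the root arcs, replace the objective by
$$(2kN^2+1)\sum_ic_i^\top y_i+\sum_e\xi_ex_e.$$
Here $x$ is the slack vector of $y$, and the $\xi_e$ are independent and uniform in $\{1,\dots,2N\}$. The new costs are again polynomially bounded integers, and the new problem has an optimal solution. The random part contributes at most $2kN^2$ on a simple exchange cycle. So every new optimal solution is also optimal for (P).

Suppose that the new problem has two different optimal slack vectors. Follow the line through them to the boundary of the optimal set. This finds a coordinate $e$ that is zero at one optimum and positive at another.

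Fix $e$ and the other random numbers. If $x_e=0$ at some optimum, then for every larger $\xi_e$ we have $x_e=0$ at all optima. So the event above occurs for at most one value of $\xi_e$. With probability at least $1/2$, the optimal slack vector $x^*$ is therefore unique.

In that case, let $x$ be the slack vector of the computed $y$ on all original coordinates. The dropped coordinates are positive in $x^*$. So $x^*+t(x-x^*)$ is feasible and optimal for small $t>0$. Uniqueness gives $x=x^*$, and $y$ is feasible.

We test the feasibility of $y$ in $N^{1+o(1)}$ time, and repeat if the test fails. ∎

*Proof of Corollary 1.2.* Normalize each $F_i$ so that $F_i(\emptyset)=0$, and give these terms zero costs. Add a vertex $v_0$ and a one-vertex term on it with value $-\sum_iF_i(V_i)$. For each $v\in V$, add an uncapacitated arc $(v,v_0)$ of cost $1$ and an uncapacitated arc $(v_0,v)$ of cost $0$.

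The resulting problem (P) is feasible and bounded. In (D), the new arcs enforce $p_{v_0}\le p_v\le p_{v_0}+1$. An integral $p$ of finite value thus has the form $p_{v_0}\mathbf 1+\mathbf 1_S$, and its value is $\sum_iF_i(S\cap V_i)$. Apply part 1 of Theorem 1.1. ∎

*Proof of Corollary 1.3.* Arcs and demands are terms, as explained in Section 1. Maximum flow is the case of a return arc of cost $-1$.

For a polymatroidal network, create a vertex for each arc. Suppose that the flow $f$ on the set $A$ of arcs leaving a node $v$ must lie in the polymatroid with rank function $g$. The vectors $(f,-f(A))$ form the base polytope on $A\cup\{v\}$ of the submodular function that equals $g(S)$ for $S\subseteq A$ and $0$ on sets containing $v$. Use this term for the leaving arcs, and the negative of the analogous base polytope for the entering arcs. The equation $\sum_iy_i=0$ then expresses consistency on arcs and conservation at nodes. ∎

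*Proof of Corollary 1.4.* By [CCJK06], the problem is NP-hard unless all the functions are minimized at the all-zero tuple, all are minimized at the all-one tuple, or all are submodular. The first two cases are trivial. The third is Corollary 1.2. ∎
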